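\documentclass{article}
\usepackage{amsmath,amssymb,a4,enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\proof}{\smallskip\noindent{\bf Proof: }}
\newcommand{\qed}{\hfill$\blacksquare$\par\medbreak}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{defi}[lemma]{Definition}
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}

\title{The Asymptotics of Early Deflation: \\
Subcubic Cost of the $QR$ Iteration on Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The eigenvalues of a dense nonsymmetric matrix are computed by reducing it
to Hessenberg form and then running the $QR$ iteration, nowadays with many
shifts at a time and with aggressive early deflation.
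The accepted estimate, which is empirical, is that the iteration needs a few
shifts per eigenvalue and therefore order $n^3$ operations.
We prove that it can be asymptotically faster.
Let $A$ be a real or complex $n \times n$ matrix with independent,
identically distributed centered entries, subject to moment and density
conditions, and let $\delta$ be a small deflation tolerance.
Take $t = \max(n^{1/2+\epsilon}, 2\sqrt{n\log(1/\delta)})$ Francis shifts
and a deflation window of order $28t$.
In exact arithmetic, with probability $1-O(1/n)$, a \emph{single} sweep
suffices: after it, early deflation alone yields the whole Schur form.
For inverse polynomial accuracy the iteration thus costs $O(n^{5/2+\epsilon})$
classical operations, a vanishing fraction of the Hessenberg reduction.
We also prove a lower bound for arbitrary shifts.
For $n^{2\epsilon} \le \log(1/\delta) \le n^{1-\epsilon}$ the two bounds match,
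and the optimal cost is of order $n^{5/2}\sqrt{\log(1/\delta)}$.
\end{abstract}

{\noindent\bf MSC-class:} 65F15; 65Y20; 60B20.

\section{Introduction}

The $QR$ algorithm computes a Schur form of an $n \times n$ matrix $A$
in two phases (\cite{Francis}, \cite{GVL}).
First, a unitary similarity fixing $e_1$ takes $A$ to an upper Hessenberg
matrix $H$ with nonnegative subdiagonal, the \textit{Hessenberg form} of $A$.
The second phase is iterative.
Given a monic polynomial $P$ of degree $t$, factor $P(H) = QR$, with $Q$ unitary
and $R$ upper triangular with nonnegative diagonal.
A \textit{sweep} replaces $H$ by the Hessenberg matrix $Q^*HQ$,
at a cost of order $tn^2$. The zeros of $P$ are the \textit{shifts}.
\textit{Francis's shifts} are the eigenvalues of the bottom $t \times t$ block of $H$.

For symmetric matrices the speed of the iteration is well understood.
Wilkinson's shift always converges \cite{Wilkinson}, and
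Leite, Saldanha and Tomei showed that its rate is cubic for generic spectra
\cite{LST2} but can be strictly quadratic \cite{LST1}.
For nonsymmetric matrices, Smale singled out the analysis of the
algorithm as a major challenge \cite{Smale}.
Banks, Garza-Vargas and Srivastava \cite{BGVS} designed new shift strategies
which, after a small random perturbation, handle any matrix in $n^3$ operations
up to logarithmic factors.
For Francis's shifts we know of no bound, even on average over Gaussian matrices.
The textbook cost of order $n^3$ rests on the observation that
a few shifts are spent on each eigenvalue \cite{GVL}.

Current libraries combine sweeps of high degree (\cite{BD}, \cite{BBM1}) with the
\textit{aggressive early deflation} of Braman, Byers and Mathias \cite{BBM2}.
These authors gave special matrices for which it makes sweeps unnecessary,
and its effect on large problems is well documented \cite{GKKS}.
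Kressner \cite{Kressner} identified it with the extraction of Ritz vectors from
a Krylov subspace and derived improved convergence bounds.
We determine the cost of this algorithm on random matrices.
It converges with high probability, it needs only about $\sqrt n$ shifts
in total, and the exponent of its cost is $5/2$.

We now specify the algorithm. Arithmetic is exact and complex.
The parameters are the number of shifts $t$, a window order $w$ and a
tolerance $\delta$.
Eigenproblems of order at most $2w$ go to a deterministic \textit{small solver},
which returns a Schur form of a matrix within $e^{-n^2}$ of its input.
On a first reading this error may be taken to be zero.
At each moment the current matrix is
\[ \begin{pmatrix} M & * \\ 0 & S \end{pmatrix}, \]
where $S$ is upper triangular and the \textit{active block} $M$ is Hessenberg.
The \textit{window} $B$ is the bottom $w \times w$ block of $M$, and the
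\textit{spike} $b \in \CC^w$ is the column immediately to its left.
The eigenvalues of $B$ are the \textit{Ritz values}.
A \textit{pass} of early deflation consists of three steps.
\begin{enumerate}[1.]
\item Call the small solver on $B$. For each distinct Ritz value $\theta$ take
a unit row vector $y_\theta$ with $y_\theta B = \theta y_\theta$.
The \textit{residual} of $\theta$ is $|y_\theta b|$.
\item Examine the Ritz values in order of increasing residual.
Orthonormalize $y_\theta$ against the vectors accepted so far, and
\textit{accept} the resulting vector $y$ if $|yb| \le \delta$.
\item Apply a unitary change of coordinates in the window whose last rows,
from the bottom up, are the accepted vectors.
Set their spike entries to zero, so that they join $S$,
and return the rest of the window to Hessenberg form.
If nothing was accepted, leave the matrix as it was before the pass.
\end{enumerate}
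This is the procedure of \cite{BBM2}, with the order of the tests fixed.
The algorithm begins with a sweep with $t$ Francis shifts and then performs passes.
It makes a new sweep on the active block only after a pass which deflates fewer than
$w/2$ eigenvalues.
An active block of order at most $2w$ is finished by the small solver.
There are no exceptional shifts and no separate test for small subdiagonal entries.

Throughout, $\FF$ is $\RR$ or $\CC$ and the entries of $A$ are independent copies of
a fixed $\FF$-valued random variable.
It has mean $0$, variance $1$, finite moments of all orders,
and a bounded density on $\FF$ of bounded variation.
Gaussian and uniform entries are examples.
Fix $\epsilon \in (0,1/2)$.
\textit{With high probability} means with probability $1 - O(1/n)$,
where the constant depends only on $\epsilon$ and on the law of the entries.

\begin{theo}
\label{theo:main}
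There is an absolute constant $C_0$ with the following property.
Suppose that
\[ 0 < \delta \le n^{-C_0}, \qquad
t \ge \max\left(n^{1/2+\epsilon},\; 2\sqrt{n\log(1/\delta)}\right), \qquad
28t \le w < n/2, \]
and run the algorithm on the Hessenberg form $H$ of $A$.
Then, with high probability:
\begin{enumerate}[(a)]
\item Every pass deflates at least $w - 14t \ge w/2$ eigenvalues.
In particular, the initial sweep is the only one.
\item The output is a Schur form of a matrix $H + E$ with $\|E\| \le 2n\delta$.
\item The algorithm uses $O(n^2w)$ operations, including those for the Schur vectors,
and $O(n/w)$ calls to the small solver.
Each call can be carried out in $O(w^3\log n)$ operations.
\end{enumerate}
\end{theo}

Thus any inverse polynomial accuracy costs $O(n^{5/2+\epsilon})$ operations,
and the cost of the dense eigenvalue problem is asymptotically that of the Hessenberg
reduction alone. No fast matrix multiplication is involved.
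By comparison, spectral bisection (\cite{BGKS1}, \cite{Colbrook}) applies to all
inputs and in finite precision, but uses full matrix products of order $n$.

Our second result says that no choice of shifts does essentially better,
even if the eigenvalues are known in advance.

\begin{theo}
\label{theo:lower}
Let $n^{2\epsilon} \le \log(1/\delta) \le n$.
With high probability the following holds.
Consider any sequence of sweeps with arbitrary shifts, and of passes with tolerance
$\delta$ and windows of order at most $w$, which deflates at least $n/4$
eigenvalues of $H$. Then the total number $\tau$ of shifts satisfies
\[ \tau + w \ge \frac{1}{50}\sqrt{n\log(1/\delta)}. \]
\end{theo}

While the active block has order at least $3n/4$, each shift costs order $n^2$.
A successful pass with a window of order $w$ and the usual dense updates costs order
$nw^2$, and it deflates at most $w$ eigenvalues.
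So a run with fixed window order costs at least a constant times $n^2(\tau + w)$.
For $n^{2\epsilon} \le \log(1/\delta) \le n^{1-\epsilon}$, the best possible cost
of such a run is therefore of order $n^{5/2}\sqrt{\log(1/\delta)}$,
and Francis's shifts attain it.

The proofs use two known results on random matrices, both stated in Section 2.
We did not try to optimize the numerical constants.

In Section 2 we isolate the properties of $H$ that we need and call such matrices regular.
Section 3 is deterministic. It shows that a polynomial of degree $k$ is controlled
by its values at the eigenvalues with $|\lambda|^2 \le k + t$, and one of degree
$n-1-k$ by its values at those with $|\lambda|^2 \ge k-t$.
Consequently the $k$-th row from the bottom of $H$ corresponds to the circle $|z|^2 = k$.
The use of potential theory to locate converged Ritz values goes back to
Kuijlaars \cite{Kuijlaars} in the Hermitian case, and sampling inequalities
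for polynomials with Gaussian weight are familiar from the study of Fekete sets \cite{AO}.

In Section 4 we study the sweep.
Francis's polynomial behaves like $z^t$, so it separates the circles
$|z|^2 = k$ and $|z|^2 = k-t$ by a factor of about $e^{t^2/2k}$, at all heights $k$ at once.
A separation of this kind does not by itself make Ritz vectors converge, since the
window may be badly conditioned, and we add an anticoncentration estimate.
Section 5 proves Theorem \ref{theo:main}. There the main point is that the errors
left by earlier passes, which are as large as the tolerance, do not obstruct later ones.
Section 6 proves Theorem \ref{theo:lower}.

\section{Regular matrices}

We assume that $n$ is large.
Write $x \lesssim y$ if $x \le \exp(n^\epsilon (\log n)^C)\,y$ for an absolute
constant $C$, and $x \asymp y$ if $x \lesssim y \lesssim x$.
Let $\Ee_m$ be the span of $e_1, \dots, e_m$.
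Let $\chi$ be the characteristic polynomial of $H$, $\Lambda$ its spectrum and
$\Pi_\lambda$ the spectral projection for $\lambda \in \Lambda$. Set
\[ \Omega = (n/e)^{n/2}, \qquad
\Delta = \{ z : |z|^2 \le n + n^{1/2+\epsilon/4} \}, \qquad \kappa = n^{C_1}, \]
where $C_1$ is the absolute constant provided by Proposition \ref{prop:regular}.

\begin{defi}
\label{defi:regular}
A Hessenberg matrix $H$ with positive subdiagonal is \emph{regular} if:
\begin{enumerate}[(a)]
\item $\|H\| \le \kappa$, the eigenvalues are simple and at least $1/\kappa$ apart,
and $\|\Pi_\lambda\| \le \kappa$, $\|\Pi_\lambda e_1\| \ge 1/\kappa$ for all
$\lambda \in \Lambda$;
\item $\Lambda \subset \Delta$ and, for all $\lambda \in \Lambda$ and $z \in \Delta$,
\[ \left| \frac{\chi(z)}{z-\lambda} \right| \le e^{n^\epsilon}\,\Omega\, e^{|z|^2/2},
\qquad |\chi'(\lambda)| \ge e^{-n^\epsilon}\,\Omega\, e^{|\lambda|^2/2}. \]
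\end{enumerate}
\end{defi}

In particular $|\chi'(\lambda)| \asymp \Omega e^{|\lambda|^2/2}$.

Let $G$ be a matrix of independent standard Gaussians over $\FF$, independent of $A$.
The next lemma allows us to replace $A$ by $A + n^{-3}G$ in the analysis;
the algorithm itself makes no such perturbation.
Item (b) adapts the usual derivation of the Hessenberg form of a Gaussian matrix
(see \cite{KV}, \cite{CGT}).

\begin{lemma}
\label{lemma:gauss}
\begin{enumerate}[(a)]
\item The laws of $A$ and $A + n^{-3}G$ are at total variation distance $O(1/n)$.
\item The Hessenberg form of $A + n^{-3}G$ has almost surely a positive subdiagonal.
Conditionally on a $\sigma$-field which determines this subdiagonal,
its entries on and above the diagonal are independent Gaussians over $\FF$
of variance $n^{-6}$.
\end{enumerate}
\end{lemma}

\proof
Translating a density of bounded variation by $h$ changes it by $O(|h|)$ in $L^1$.
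Summing over the $n^2$ entries gives (a).

The Hessenberg basis is defined by $v_1 = e_1$ and by taking for $v_{l+1}$ the
normalized component of $(A + n^{-3}G)v_l$ orthogonal to $v_1, \dots, v_l$.
Given $A$ and $Gv_1, \dots, Gv_{l-1}$, the vectors $v_1, \dots, v_l$ are known
and $Gv_l$ is a standard Gaussian vector.
Its coordinates $g_{il} = v_i^*Gv_l$, $i \le l$, are then standard Gaussians,
independent of its component $o_l$ orthogonal to $v_1, \dots, v_l$.
The basis and the subdiagonal are functions of $A$ and the $o_l$ alone,
and the subdiagonal is almost surely positive.
By induction the $g_{il}$ are independent of each other and of $(A, o_1, \dots, o_n)$.
The $(i,l)$ entry of the Hessenberg form is $v_i^*Av_l + n^{-3}g_{il}$.
\qed

We use the following two known results.

\smallskip\noindent
\textbf{Conditioning} (\cite{BGKS1} for $\FF = \CC$, \cite{BGKS2} for $\FF = \RR$).
There is an absolute constant $C$ such that, for every $A_0 \in \FF^{n \times n}$
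with $\|A_0\| \le 2n$, with probability $1 - O(1/n)$
the eigenvalues of $A_0 + n^{-3}G$ are at least $n^{-C}$ apart and its
spectral projections have norm at most $n^C$.

\smallskip\noindent
\textbf{Local circular law} (\cite{AEK}, Section 2; earlier versions are in
\cite{BYY}, \cite{Yin}).
Fix $\epsilon', D > 0$ and a smooth compactly supported function $f$ on $\CC$.
With probability $1 - O(n^{-D})$ all eigenvalues of $A$ satisfy
$|\lambda|^2 \le n + n^{1/2+\epsilon'}$.
Also, uniformly in $|z| \le 2\sqrt n$ and $1 \le r \le 16\sqrt n$,
with probability $1 - O(n^{-D})$,
\begin{equation}
\left| \sum_{\lambda \in \Lambda} f\Big(\frac{\lambda - z}{r}\Big)
- \frac1\pi \int_{|\zeta|^2 \le n} f\Big(\frac{\zeta - z}{r}\Big)\, d^2\zeta \right|
\le n^{\epsilon'}.
\label{eq:local}
\end{equation}

\begin{prop}
\label{prop:regular}
For a suitable absolute constant $C_1$, the Hessenberg form of $A$ is regular
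with high probability.
\end{prop}

\proof
Conditions (a) and (b) are invariant under unitary similarities fixing $e_1$,
so we check them on the dense matrix.
For (a) we use $A + n^{-3}G$.
With high probability the Frobenius norms of $A$ and $G$ are at most $2n$.
The conditioning result then gives everything except the bound on $\Pi_\lambda e_1$.

Let $A'$ be the bottom block of order $n-1$ and let $c$ be the column to its left.
With high probability $A'$ also has inverse polynomial gaps and polynomially bounded
spectral projections.
The Gaussian part of $c$ is independent of $A'$, so with high probability
$|vc| \ge n^{-5}$ for every unit left eigenvector $v$ of $A'$.
Let $(l_1, l')$ be a unit left eigenvector of the full matrix, with eigenvalue $\lambda$.
Then $\|\Pi_\lambda e_1\| \ge |l_1|$, and both $\|l'(A' - \lambda)\|$ and $|l'c|$
are $O(n|l_1|)$.
Expand $l'$ in left eigenvectors of $A'$.
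All components, except the one whose eigenvalue is closest to $\lambda$,
are at most $n^{O(1)}|l_1|$.
So either $|l_1| \ge n^{-O(1)}$, or $l'$ is within $n^{O(1)}|l_1|$ of a unit left
eigenvector $v$. In the second case $n^{-5} \le |vc| \le n^{O(1)}|l_1|$.
This proves (a).

For (b) we use $A$. The inclusion $\Lambda \subset \Delta$ is part of the local law.
Take $\epsilon' = \epsilon/2$ in (\ref{eq:local}).
Both terms there are $O(n)$-Lipschitz in $z$, so a union bound over a grid gives
(\ref{eq:local}), with $2n^{\epsilon/2}$ on the right, simultaneously for all $z$
and all dyadic $r$.
Applied to a bump function, this shows that each unit disc
contains $O(n^{\epsilon/2})$ eigenvalues.

Let $h$ be smooth, equal to $\log|\zeta|$ for $|\zeta| \ge 1$ and constant for
$|\zeta| \le 1/2$.
Then $f(\zeta) = h(\zeta) - h(\zeta/2) - \log 2$ has compact support.
If $8\sqrt n \le 2^J < 16\sqrt n$, then $h(\zeta) - \sum_{0 \le i<J} f(2^{-i}\zeta)$
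is constant on $|\zeta| \le 4\sqrt n$.
The two measures compared in (\ref{eq:local}) have the same mass.
Hence, for $z \in \Delta$,
\[ \sum_{\lambda \in \Lambda} h(\lambda - z)
= \frac1\pi \int_{|\zeta|^2 \le n} \log|\zeta - z|\, d^2\zeta + O(n^{\epsilon/2}\log n). \]
The integral term equals $\log\Omega + |z|^2/2$ for $|z|^2 \le n$ and $n\log|z|$ otherwise.
On $\Delta$ it is therefore $\log\Omega + |z|^2/2 + O(n^{\epsilon/2})$.
Let $\lambda_z$ be an eigenvalue closest to $z$.
The others are at distance at least $1/(2\kappa)$ from $z$, and $O(n^{\epsilon/2})$ of
them are within distance $1$. Thus
\[ \log\left| \frac{\chi(z)}{z - \lambda_z} \right|
= \log\Omega + \frac{|z|^2}{2} + O(n^{\epsilon/2}\log n). \]
Replacing $\lambda_z$ by another eigenvalue can only decrease the left side.
Both inequalities in (b) follow.
\qed

Set $\rho = 1/(100n\kappa)$ and $D_\lambda = \{z : |z - \lambda| < \rho\}$.
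We fix $C_0$ so that $4n^{2-C_0}\kappa \le \rho$.

\begin{lemma}
\label{lemma:stable}
Let $H$ be regular, $\delta \le n^{-C_0}$ and $\|E\| \le 2n\delta$.
Outside the discs $D_\lambda$ we have $\|(z - H - E)^{-1}\| \le 2n\kappa/\rho$.
Each $D_\lambda$ contains exactly one eigenvalue of $H+E$, which is simple, and its
spectral projection satisfies $\|\tilde\Pi_\lambda\| \le 2n\kappa$ and
$\|\tilde\Pi_\lambda - \Pi_\lambda\| \lesssim \delta$.
\end{lemma}

\proof
Outside the discs $\|(z-H)^{-1}\| \le n\kappa/\rho$, and $\|E\|\,n\kappa/\rho \le 1/2$.
Sum the Neumann series and integrate over $\partial D_\lambda$.
The rank of the projection is constant along the segment from $H$ to $H+E$.
\qed

\section{Polynomials on the spectrum}

In this section $H$ is regular. Let $n^{1/2+\epsilon} \le t \le n$ and put
\[ \Theta = t^2/n \ge n^{2\epsilon}. \]
Every factor hidden by $\lesssim$ is $e^{o(\Theta)}$.
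For a polynomial $f$ define
\[ |f|_k = \max_{|z|^2 = k} |f(z)|, \qquad
|f|_\Lambda = \max_{\lambda \in \Lambda} |f(\lambda)|\,e^{-|\lambda|^2/2}. \]
If $f$ has degree $k$ and leading coefficient $a$, then $|f|_k \ge |a|k^{k/2}$.
If $\deg f < n$, Lagrange interpolation at $\Lambda$ and
Definition \ref{defi:regular}(b) give
\begin{equation}
|f|_k \lesssim e^{k/2}\,|f|_\Lambda, \qquad 0 \le k \le n.
\label{eq:lagrange}
\end{equation}
Put $\gamma_k = (k/e)^{k/2}$.
The derivative of $(k\log x - x)/2$ is $(k-x)/(2x)$, and integration yields
\begin{equation}
x^{k/2}e^{-x/2} \le \gamma_k\, e^{-(x-k)^2/8n}, \qquad 1 \le k \le n, \quad 0 \le x \le 2n.
\label{eq:peak}
\end{equation}

\begin{lemma}
\label{lemma:sampling}
Let $1 \le k < n$.
\begin{enumerate}[(a)]
\item If $\deg f \le k$, $\lambda \in \Lambda$ and $x = |\lambda|^2 \ge k$, then
$|f(\lambda)|e^{-x/2} \lesssim e^{-(x-k)^2/8n}|f|_\Lambda$.
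\item If $\deg f \le k$ and $f \ne 0$, the maximum defining $|f|_\Lambda$ is attained
in the disc $|\lambda|^2 \le k+t$. This disc contains more than $k$ eigenvalues.
\item If $\deg f \le n-1-k$, then
$|f|_k \lesssim \max\{|f(\lambda)| : \lambda \in \Lambda,\ |\lambda|^2 \ge k-t\}$.
\end{enumerate}
\end{lemma}

\proof
The maximum principle for $f(z)/z^k$ outside the circle $|z|^2 = k$ gives
$|f(\lambda)| \le (x/k)^{k/2}|f|_k$.
Now (a) follows from (\ref{eq:lagrange}) and (\ref{eq:peak}).
For $x > k+t$ the bound in (a) is strictly smaller than $|f|_\Lambda > 0$,
which proves the first statement of (b).
If the disc contained at most $k$ eigenvalues, the monic polynomial vanishing exactly
at them would contradict that statement.

For (c), assume $f \ne 0$ and let $F(z) = z^kf(z)$. By (\ref{eq:lagrange}),
$\gamma_k|f|_k \lesssim |F|_\Lambda$.
If $|\lambda|^2 < k-t$, then $|f(\lambda)| \le |f|_k$, and (\ref{eq:peak}) gives
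\[ |F(\lambda)|e^{-|\lambda|^2/2} \le e^{-\Theta/8}\gamma_k|f|_k < |F|_\Lambda. \]
So $|F|_\Lambda$ is attained at some $\lambda$ with $|\lambda|^2 \ge k-t$.
There $|F|_\Lambda \le \gamma_k|f(\lambda)|$, again by (\ref{eq:peak}).
\qed

Polynomials enter through the following identity.
Let $X$ be a square matrix whose first $j-1$ columns are in Hessenberg form.
Let $\beta_j(X)$ be the product of their subdiagonal entries, and let $X_{>j}$ be
the block obtained by deleting the first $j$ rows and columns.
The minor of $z-X$ without row $1$ and column $j$ is block triangular, so Cramer's rule reads
\begin{equation}
e_j^*(z - X)^{-1}e_1 = \beta_j(X)\,\frac{\det(z - X_{>j})}{\det(z - X)}.
\label{eq:cramer}
\end{equation}
Write $\beta_j = \beta_j(H)$, and let $p_k$ be the characteristic polynomial of the
bottom $k \times k$ block of $H$. Taking residues in (\ref{eq:cramer}), we get
\begin{equation}
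e_{n-k}^*\Pi_\lambda e_1 = \frac{\beta_{n-k}\,p_k(\lambda)}{\chi'(\lambda)},
\qquad \text{hence} \qquad |\beta_{n-k}\,p_k|_\Lambda \lesssim \Omega.
\label{eq:residue}
\end{equation}

\begin{lemma}
\label{lemma:beta}
For $1 \le k < n$ we have $\beta_{n-k} \asymp \Omega/\gamma_k$ and
$|p_k|_k \lesssim k^{k/2}$.
For $1 \le d < k$ we have $\beta_{n-k+d}/\beta_{n-k} \gtrsim (k-d)^{d/2}$.
\end{lemma}

\proof
Put $j = n-k$. By (\ref{eq:lagrange}) and (\ref{eq:residue}),
\[ \beta_j k^{k/2} \le \beta_j|p_k|_k \lesssim \Omega e^{k/2}. \]
There is a monic $f$ of degree $j-1$ with $f(H)e_1 = \beta_je_j$.
Applying $\Pi_\lambda$ gives $|f(\lambda)| \le \kappa^2\beta_j$.
Since $z^kf(z)$ is monic of degree $n-1$, (\ref{eq:peak}) gives
\[ 1 = \left| \sum_{\lambda \in \Lambda} \frac{\lambda^kf(\lambda)}{\chi'(\lambda)} \right|
\lesssim \frac{\beta_j\gamma_k}{\Omega}. \]
The two displays prove the first two claims. For the last one, note that
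$\log(\gamma_k/\gamma_{k-d}) = \frac12\int_{k-d}^k \log x\,dx$.
\qed

\section{Francis's sweep}

From here until the end of Section 5 the parameters are those of Theorem \ref{theo:main}.
Let $P$ be the shift polynomial of the first sweep.
It depends only on the bottom $t \times t$ block of $H$, and it equals $p_t$
up to the error of the small solver.
Changing the entry $H_{1n}$ leaves $P$ unchanged and adds a nonzero constant to $\chi$.
By Lemma \ref{lemma:gauss}, $P(H)$ is therefore invertible with high probability,
and we assume that it is.

\begin{lemma}
\label{lemma:P}
Let $H$ be regular, and let $P_1$ be the monic factor of $P$ which collects the zeros
of modulus greater than $2\sqrt t$.
\begin{enumerate}[(a)]
\item $|P(z)| \lesssim \max(|z|^2, t)^{t/2}$ for all $z$.
\item $\deg P_1 \le n^\epsilon(\log n)^{O(1)} < t$, and
$|P(z)| \gtrsim |z|^t\,|P_1(z)|$ for $16t \le |z|^2 \le 2n$.
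\end{enumerate}
\end{lemma}

\proof
We have $|P - p_t|_t \le t(2\kappa + \sqrt t)^te^{-n^2} \le 1$.
By Lemma \ref{lemma:beta}, $|P|_t \le e^Nt^{t/2}$ with $N = n^\epsilon(\log n)^{O(1)}$.
The maximum principle, inside and outside the circle, gives (a).

Let $F(\zeta) = \prod (1 - \theta\zeta/\sqrt t)$, where $\theta$ runs over the zeros of $P$.
Then $F(0) = 1$ and $|F| \le e^N$ on the unit disc.
By Jensen's formula, $\deg P_1 \le N/\log 2$.
Let $F_0$ be the product without the factors coming from $P_1$.
These factors have modulus at least $1$ on the unit circle, so $|F_0| \le e^N$ on the disc.
Moreover $F_0(0) = 1$, and $F_0$ has no zeros in $|\zeta| < 1/2$.
Harnack's inequality for $N - \log|F_0|$ gives $|F_0| \ge e^{-2N}$ on $|\zeta| \le 1/4$.
Finally, $P(z) = z^{t - \deg P_1}P_1(z)F_0(\sqrt t/z)$.
\qed

Write $P(H) = QR$, let $q_1, \dots, q_n$ be the columns of $Q$, and let
$T = Q^*HQ = RHR^{-1}$ be the result of the sweep.
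Then $q_j \in \Ee_{j+t}$ for $j \le n-t$, and $q_1, \dots, q_j$ span the vectors
$f(H)P(H)e_1$ with $\deg f < j$.
Our main object is the vector valued rational function
\[ \xi(z) = R_{11}(z - T)^{-1}e_1 = Q^*(z - H)^{-1}P(H)e_1. \]
Its residue at $\lambda$ has norm at most $\kappa|P(\lambda)|$.
We shall see that its coordinate $\xi_{n-k}$ has size roughly $k^{t/2}$.
Different heights are separated by the inequality
\begin{equation}
(x-t)^{t/2} \le e^{-\Theta/2}\,x^{t/2}, \qquad t \le x \le n.
\label{eq:gap}
\end{equation}

\begin{prop}
\label{prop:upper}
Let $H$ be regular, $1 \le k < n$ and $j = n-k$.
\begin{enumerate}[(a)]
\item If $i \ge j$ and $\dist(z,\Lambda) \ge \rho$, then
$|\xi_i(z)| \lesssim (k+t)^{t/2}$.
\item If $k > t$, then $c_j = e_{j+t}^*q_j$ is positive and
$c_j \gtrsim \big((k-t)/(k+t)\big)^{t/2}$.
\end{enumerate}
\end{prop}

\proof
By (\ref{eq:cramer}), $\xi_i = f_i/\chi$, where $f_i$ has degree $n-i \le k$ and leading
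coefficient $\alpha_i = R_{11}\beta_i(T) > 0$.
The bound on residues gives
$|f_i(\lambda)|e^{-|\lambda|^2/2} \lesssim \Omega|P(\lambda)|$.
By Lemmas \ref{lemma:sampling}(b) and \ref{lemma:P}(a),
\[ |f_i|_\Lambda \lesssim \Omega\,(k+t)^{t/2}. \]
So every residue $f_i(\lambda)/\chi'(\lambda)$ of $\xi_i$ has modulus
$\lesssim (k+t)^{t/2}$, and partial fractions give (a).

For $i = j$, (\ref{eq:lagrange}) gives
$\alpha_jk^{k/2} \lesssim e^{k/2}\Omega(k+t)^{t/2}$.
By Lemma \ref{lemma:beta} this means $\alpha_j \lesssim \beta_j(k+t)^{t/2}$.
Now
\[ H^{j-1}P(H)e_1 = R_{11}QT^{j-1}e_1 \in \alpha_jq_j + \Ee_{j+t-1}. \]
Comparing coordinates $j+t$ shows that $c_j = \beta_{j+t}/\alpha_j$.
Lemma \ref{lemma:beta} now gives (b).
\qed

The lower bound on $\xi$ uses randomness once more.
Let $\Nn$ be the set of points of the lattice $(\rho/n)(\ZZ + i\ZZ)$ with $|z|^2 \le n$.
It has $n^{O(1)}$ elements.
A \textit{test point} is a point of $\Nn$ at distance at least $\rho$ from $\Lambda$
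and at least $\rho/(2n)$ from the zeros of $P$.

\begin{prop}
\label{prop:anti}
With high probability $H$ is regular and
\[ |\xi_{n-K}(z)| \gtrsim (K - 4t)^{t/2} \]
for every $K$ with $28t \le K \le n-2$ and every test point $z$ with $|z|^2 \le K - 5t$.
\end{prop}

\proof
We work with $A + n^{-3}G$.
Put $k = K+1$ and $j = n-k$, so that the coordinate in question is $\xi_{j+1}$.
For a vector $v$, let $v^\perp$ be its component orthogonal to $q_1, \dots, q_j$.
For $z \in \Nn$ put
\[ u = P_z(H)e_1, \qquad P_z(\zeta) = \frac{P(\zeta) - P(z)}{z - \zeta}. \]
Then $u \in \Ee_t$ and $u^\perp \in \Ee_{j+t}$.

Condition on the $\sigma$-field of Lemma \ref{lemma:gauss} and on all columns of $H$
except column $j+t$.
This fixes $P$, because $j + t \le n - t$.
It also fixes $u$ and the first $j$ columns of $P(H)$, which involve only $P$ and the first
$j+t-1$ columns of $H$.
Hence it fixes $q_1, \dots, q_j$, $c_j$ and $u^\perp$.
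Since $(Hq_j)^\perp = T_{j+1,j}\,q_{j+1}$,
\[ T_{j+1,j}\; u^*q_{j+1} = (u^\perp)^*Hq_j = \text{constant} + n^{-3}c_j\,(u^\perp)^*g, \]
where $g$ is a standard Gaussian vector in $\FF^{j+t}$.
The probability that this has modulus less than $a\,n^{-3}c_j\|u^\perp\|$ is $O(a)$.
(If $\FF = \RR$, use the larger of the real and imaginary parts of $u^\perp$.)
Take $a = n^{-2}/|\Nn|$ and sum over $K$ and $z$.
As $T_{j+1,j} \le \|H\|$, with high probability $H$ is regular and
\begin{equation}
|q_{j+1}^*u| \gtrsim c_j\,\|u^\perp\| \qquad \text{for all $K$ and all $z \in \Nn$.}
\label{eq:anti}
\end{equation}

The rest is deterministic. Let $z$ be a test point with $|z|^2 \le K-5t$,
and let $r = Q\xi(z) = (z-H)^{-1}P(H)e_1$.
Then $r - u = P(z)(z-H)^{-1}e_1$, so by Lemma \ref{lemma:P}(a)
\begin{equation}
\|r - u\| \lesssim (K - 5t)^{t/2}.
\label{eq:ru}
\end{equation}
We have $r^\perp = r - h(H)P(H)e_1$ for a polynomial $h$ of degree less than $j$.
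Thus $r^\perp = f(H)r$, where $f(\zeta) = 1 - (z - \zeta)h(\zeta)$ has degree at most $j$
and $f(z) = 1$.
Applying $\Pi_\lambda$ gives $|f(\lambda)P(\lambda)| \lesssim \|r^\perp\|$ for all $\lambda$.
The degree of $fP_1$ is at most $n - 1 - (k-t)$.
Lemmas \ref{lemma:sampling}(c) and \ref{lemma:P}(b) then yield
\[ 1 \lesssim |P_1(z)| \le |fP_1|_{k-t}
\lesssim \max_{|\lambda|^2 \ge k-2t} |f(\lambda)P_1(\lambda)|
\lesssim (k-2t)^{-t/2}\,\|r^\perp\|. \]
The first inequality holds because $|P_1(z)| \ge (\rho/2n)^{\deg P_1}$.
By (\ref{eq:gap}) and (\ref{eq:ru}), also $\|u^\perp\| \gtrsim (k-2t)^{t/2}$.
From (\ref{eq:anti}) and Proposition \ref{prop:upper}(b),
\[ |q_{j+1}^*u| \gtrsim \left( \frac{(k-t)(k-2t)}{k+t} \right)^{t/2} \ge (K-4t)^{t/2}. \]
Using (\ref{eq:gap}) and (\ref{eq:ru}) again, we get the same bound for
$\xi_{j+1}(z) = q_{j+1}^*r$.
\qed

\section{Convergence of early deflation}

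A pass discards entries of size up to $\delta$, and the next pass must detect
residuals below $\delta$.
Normwise perturbation bounds are therefore insufficient.
What saves the argument is the position of the discarded entries:
they multiply coordinates of $\xi$ which are much smaller than the one
at the top of the new window.

\begin{prop}
\label{prop:pass}
Assume the conclusion of Proposition \ref{prop:anti}.
Consider a pass which is preceded only by the initial sweep and by passes
that deflated at least $w - 14t$ eigenvalues each.
Then this pass also deflates at least $w - 14t$ eigenvalues.
\end{prop}

\proof
Let $m$ be the number of eigenvalues already deflated.
Put $K = m + w$ and $j = n-K$, so that the spike lies in column $j$
and $28t \le K \le n-2$.
Replace the window by the nearby matrix whose Schur form the small solver returns,
and call that matrix $B$. The current matrix is then
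\[ \begin{pmatrix} M & * \\ 0 & S \end{pmatrix} = W^*\tilde TW,
\qquad \tilde T = T + E + F. \]
Here $W$ is unitary, $E$ collects the discarded spike entries and $F$ the errors of
the small solver, so that $\|E\| \le n\delta$ and $\|F\| \le ne^{-n^2} \le n\delta$.
Since $w - 14t \ge 6t$, all earlier windows lie within the last $K - 6t$ coordinates.
Hence $W$ fixes $e_1, \dots, e_j$, and $E$ vanishes outside the columns
$i \ge n - (K-6t)$.

Let $\tilde\xi(z) = R_{11}(z - \tilde T)^{-1}e_1$.
Then $\tilde\xi - \xi = (z - \tilde T)^{-1}(E+F)\xi$.
Apply Lemma \ref{lemma:stable} and Proposition \ref{prop:upper}(a), the latter
with $k = K - 6t$ for $E\xi$ and with $k = n-1$ for $F\xi$. We obtain
\begin{equation}
\|\tilde\xi(z) - \xi(z)\| \lesssim (K-5t)^{t/2}, \qquad \dist(z,\Lambda) \ge \rho.
\label{eq:perturb}
\end{equation}
The vector $W^*\tilde\xi(z)$ consists of $\eta(z) = R_{11}(z - M)^{-1}e_1$ followed by zeros.
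By (\ref{eq:cramer}),
\begin{equation}
\varphi(z) := \tilde\xi_j(z) = \eta_j(z)
= R_{11}\beta_j(T)\,\frac{\det(z - B)}{\det(z - M)}.
\label{eq:phi}
\end{equation}

Call $\lambda \in \Lambda$ \textit{deep} if $|\lambda|^2 \le K - 6t$ and $D_\lambda$
contains an eigenvalue $\tilde\lambda$ of $M$.
A Ritz value $\theta$ is \textit{attached} to $\lambda \in \Lambda$ if
$|\theta - \lambda| < 1/(2\kappa)$.
Ritz values are counted with multiplicity, and each is attached to at most one eigenvalue.
We prove three claims.

\smallbreak\noindent\textbf{(a)}
\textit{Every deep $\lambda$ has an attached Ritz value.
If it has exactly one, the residual of that Ritz value is at most $e^{-\Theta/3}$.}

The annulus $2\rho \le |z - \lambda| \le 3\rho$ contains more than $n$ points of $\Nn$,
all with $|z|^2 \le K-5t$.
Each zero of $P$ is closer than $\rho/(2n)$ to at most one of them,
so the annulus contains a test point $z_0$.
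By Proposition \ref{prop:anti}, (\ref{eq:perturb}) and (\ref{eq:gap}),
\[ |\varphi(z_0)| \gtrsim (K-4t)^{t/2}. \]
Let $x$ be the residue of $\eta$ at $\tilde\lambda$.
The residue of $\xi$ at $\lambda$ has norm at most $\kappa|P(\lambda)|$.
Integrating (\ref{eq:perturb}) over $\partial D_\lambda$ and using
Lemma \ref{lemma:P}(a), we find
\begin{equation}
\|x\| \lesssim (K-5t)^{t/2}.
\label{eq:x}
\end{equation}

Suppose that at most one Ritz value is attached to $\lambda$.
If there is none, put $\psi(z) = (z - \tilde\lambda)\varphi(z)$.
If there is one, call it $\theta$ and put
$\psi(z) = (z - \tilde\lambda)\varphi(z)/(z - \theta)$.
By (\ref{eq:phi}), $\psi$ has at most $2n$ zeros and poles in $\CC$,
all at distance at least $1/(2\kappa) = 50n\rho$ from $\lambda$.
Since $\rho \le |z_0 - \tilde\lambda| \le 4\rho$, each linear factor changes by a
relative amount at most $1/(12n)$ between $\tilde\lambda$ and $z_0$. Therefore
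\begin{equation}
|\psi(\tilde\lambda)| \ge \tfrac12|\psi(z_0)| \ge \tfrac12\rho\,|\varphi(z_0)|
\gtrsim (K-4t)^{t/2}.
\label{eq:psi}
\end{equation}
In the first case $\psi(\tilde\lambda) = x_j$, and (\ref{eq:psi}) contradicts
(\ref{eq:x}) and (\ref{eq:gap}).
In the second case, let a subscript $B$ denote the window coordinates.
The window rows of $(z - M)\eta = R_{11}e_1$ read $(z - B)\eta_B = \varphi\,b$. Hence
\[ y_\theta\,\eta_B(z) = (y_\theta b)\,\frac{\varphi(z)}{z - \theta}
= (y_\theta b)\,\frac{\psi(z)}{z - \tilde\lambda}. \]
Taking residues at $\tilde\lambda$ gives
$|y_\theta b| \le \|x\|/|\psi(\tilde\lambda)| \lesssim e^{-\Theta/2}$.

\smallbreak\noindent\textbf{(b)}
\textit{If $\theta$ is the only Ritz value attached to a deep $\lambda$,
then $\theta$ is accepted.}

Put $\theta_0 = \theta$, $\lambda_0 = \lambda$ and $r_0 = e^{-\Theta/3}$.
Let $\theta_1, \dots, \theta_p$ be the Ritz values accepted before $\theta$ is examined.
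By (a) and the order of the tests, all of $\theta_0, \dots, \theta_p$ have
residual at most $r_0$.
Discarding the spike entries accepted so far would make $\theta_1, \dots, \theta_p$
eigenvalues of a matrix to which Lemma \ref{lemma:stable} applies.
So they lie in distinct discs $D_{\lambda_1}, \dots, D_{\lambda_p}$.
None of these is $D_{\lambda_0}$, since only $\theta$ is attached to $\lambda_0$.

Let $y_l$ be $y_{\theta_l}$, extended by zeros to the whole active block.
Then $\|y_l(M - \theta_l)\| \le r_0$.
The spectral projections $\Pi^M_\nu$ of $M$ are leading blocks of those of $W^*\tilde TW$,
so they have norm at most $2n\kappa$.
An eigenvalue $\nu$ of $M$ outside $D_{\lambda_l}$ satisfies
$|\nu - \theta_l| \ge 1/(3\kappa)$, and therefore
\[ \|y_l\Pi^M_\nu\| \le 6n\kappa^2r_0 \le \frac{1}{4n}. \]
The projections sum to the identity. Hence $D_{\lambda_l}$ contains an eigenvalue $\nu_l$
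of $M$, and $\|y_l\Pi^M_{\nu_l}\| \ge 1/2$.
Let $y = \sum a_ly_l$ be the unit vector tested for $\theta$, and choose $l$ with
$|a_l|$ maximal. Then
\[ 2n\kappa \ge \|y\,\Pi^M_{\nu_l}\| \ge \tfrac12|a_l| - \tfrac14|a_l|. \]
All coefficients are thus at most $8n\kappa$.
The spike entry of $y$ is at most $8n^2\kappa r_0 \le e^{-\Theta/4} \le \delta$.

\smallbreak\noindent\textbf{(c)}
\textit{At least $w - 14t$ deep eigenvalues have exactly one attached Ritz value.}

By Lemma \ref{lemma:sampling}(b), more than $K - 7t$ eigenvalues of $H$ satisfy
$|\lambda|^2 \le K-6t$.
Each of their discs $D_\lambda$ contains one eigenvalue of $\tilde T$, and at most $m$
of these belong to $S$.
So there are at least $w - 7t$ deep eigenvalues.
Let $N_1$ of them have one attached Ritz value and let $N_2$ have more.
By (a), $N_1 + N_2 \ge w - 7t$, while $N_1 + 2N_2 \le w$. Thus $N_1 \ge w - 14t$.

Claims (b) and (c) prove the proposition.
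\qed

{\noindent\bf Proof of Theorem \ref{theo:main}: }
Item (a) follows from Propositions \ref{prop:anti} and \ref{prop:pass} by induction.
At most $n$ entries of size at most $\delta$ are discarded, and the small solver
adds at most $ne^{-n^2} \le n\delta$. This gives (b).
The sweep costs $O(tn^2)$. There are at most $2n/w$ passes, and each costs $O(nw^2)$
besides its call to the small solver.

It remains to exhibit a small solver of cost $O(w^3\log n)$.
Its input is a Hessenberg matrix of order at most $2w$ and norm at most $2\kappa$.
Set to zero the subdiagonal entries smaller than $e^{-2n^2}$, and treat each resulting
diagonal block separately. Its characteristic polynomial is computed in $O(w^3)$ operations.
Renegar's algorithm \cite{Renegar} approximates within $\varepsilon$ all zeros of a
polynomial of degree $d$ with zeros in $|z| \le R$, using
$O(d^2\log d\,\log\log(R/\varepsilon) + d^3\log d)$ operations.
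Take $\varepsilon = e^{-n^4}$.
The characteristic polynomial of the block is an affine function of its last column.
The linear part is triangular: up to sign, it sends $e_i$ to the leading principal
characteristic polynomial of order $i-1$, times a product of subdiagonal entries.
Its inverse has norm $e^{O(n^3)}$.
So a change of norm less than $e^{-2n^2}$ in the last column makes the computed zeros exact
eigenvalues. Using them as shifts gives a Schur form in $O(w^3)$ further operations.
\qed

\section{Geometry of invariant subspaces}

A run with few shifts and a small window produces an invariant subspace
which has a large intersection with a coordinate subspace.
We show that regular matrices have no such invariant subspaces, even after a perturbation.

\begin{prop}
\label{prop:rank}
Let $H$ be regular, $n^{2\epsilon} \le \log(1/\delta) \le n$ and $\|E\| \le 2n\delta$.
If $V$ is an invariant subspace of $H+E$ of dimension $m \in [n/4, 3n/4]$, then
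\[ \dim(V \cap \Ee_m) \le m - \frac{1}{50}\sqrt{n\log(1/\delta)}. \]
\end{prop}

\proof
Put $k = n-m$ and $r = m - \dim(V \cap \Ee_m)$.
Let $d$ be the largest even integer with $128d^2 \le n\log(1/\delta)$, and put $u = d^2/n$.
Then $d \le k/2$, $d < m$ and $\delta \le e^{-128u}$.
Every factor hidden by $\lesssim$ is $e^{o(u)}$.
For a matrix $X$, let $[X]$ be its block with rows $i > m$ and columns $l \le m$.
Let $\sigma_1 \ge \sigma_2 \ge \cdots$ be the singular values of $k^{-d/2}[H^d]$.

Let $\lambda \in \Lambda$ have $x = |\lambda|^2 \ge k$, and let $i > m$.
By (\ref{eq:residue}) and Lemma \ref{lemma:sampling}(a),
$|e_i^*\Pi_\lambda e_1| \lesssim e^{-(x-k)^2/8n}$.
As $\Pi_\lambda$ has rank one,
$\|e_i^*\Pi_\lambda\| \le \kappa^2|e_i^*\Pi_\lambda e_1|$.
Also $(x/k)^{d/2} \le e^{2d(x-k)/n}$, because $k \ge n/4$. Therefore
\begin{equation}
k^{-d/2}\,\big\| [\lambda^d\Pi_\lambda] \big\|
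\lesssim \exp\left( \frac{2d(x-k)}{n} - \frac{(x-k)^2}{8n} \right).
\label{eq:terms}
\end{equation}
The exponent is at most $8u$ for all $x$, and at most $-64u$ for $x \ge k + 32d$.
For $x < k$ the left side is at most $\kappa$.
Summing over $\lambda$ gives $\sigma_1 \lesssim e^{8u}$.

The block $[H^d]$ vanishes outside a triangular $d \times d$ corner.
The diagonal entries of this corner are $\beta_{m+a}/\beta_{m+a-d}$, $1 \le a \le d$.
By Lemma \ref{lemma:beta} they are $\gtrsim (k-d)^{d/2} \ge k^{d/2}e^{-4u}$.
Taking the determinant, we get
\[ e^{-4u} \lesssim (\sigma_1 \cdots \sigma_d)^{1/d} \le (\sigma_1\sigma_{d/2})^{1/2},
\qquad \text{so} \qquad \sigma_{d/2} \gtrsim e^{-16u}. \]

On the other hand, with the projections of Lemma \ref{lemma:stable}, let
\[ X = \sum_{|\lambda|^2 \le k + 32d} \lambda^d\,\tilde\Pi_\lambda. \]
This is a polynomial in $H+E$, so it maps $V \cap \Ee_m$ into $V$.
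The subspace $V \cap \Ee_m$ has codimension $r$ in $\Ee_m$, and the image of $V$ in
$\CC^n/\Ee_m$ has dimension $r$.
Hence $[X]$ has rank at most $2r$.
In the sum defining $X$ we have $|\lambda|^d \le k^{d/2}e^{64u}$.
By Lemma \ref{lemma:stable} and (\ref{eq:terms}),
\[ k^{-d/2}\,\big\| [H^d] - [X] \big\|
\lesssim \delta e^{64u} + e^{-64u} \le 2e^{-64u}. \]
If $2r < d/2$, the left side would be at least $\sigma_{d/2}$, a contradiction.
Thus $r \ge d/4 \ge \frac{1}{50}\sqrt{n\log(1/\delta)}$.
\qed

{\noindent\bf Proof of Theorem \ref{theo:lower}: }
Assume that $H$ is regular. We may also assume $\tau + w \le n/4$.
Stop the run as soon as $n/4$ or more eigenvalues have been deflated.
The active block then has order $m \in [n/2, 3n/4]$.
Let $U$ be the product of all unitary transformations applied so far.
Then $V = U\Ee_m$ is invariant under some $H+E$ with $\|E\| \le 2n\delta$.
Each shift contributes to $U$ a Hessenberg factor, which maps $\Ee_i$ into $\Ee_{i+1}$.
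Each pass contributes a factor which fixes $e_1, \dots, e_{m-w}$.
Therefore $U\Ee_{m-w-\tau} \subset V \cap \Ee_m$,
and Proposition \ref{prop:rank} gives the result.
\qed

\section{Conclusion}

In the classical analysis, a shift is good when it is close to the next eigenvalue,
and one asks for the order of convergence of the corner entry.
With a large window and a two-dimensional spectrum, another effect dominates:
a shift near the origin helps to sort all the eigenvalues by modulus.
The proof of Theorem \ref{theo:main} uses only two facts about $P$.
It depends only on the bottom $t \times t$ block, and it satisfies $|P|_t \lesssim t^{t/2}$.
In particular the theorem also holds for $P(z) = z^t$.

The gain persists with fast matrix multiplication.
If the sweep is blocked as in \cite{BBM1}, all but $O(nw^2\log n)$ operations belong to
$O(n^2/w^2)$ products of matrices of order $O(w)$.
With products of exponent $\omega > 2$, the cost at inverse polynomial accuracy
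becomes $n^{1+\omega/2+O(\epsilon)}$.
For small $\epsilon$ this is less than one such product of order $n$.

Two questions are left open.
The first is the effect of rounding errors, since our arithmetic is exact.
The second is the behavior for windows much smaller than $\sqrt n$.
This regime includes library settings in which $w$ stays bounded, as well as
Wilkinson's shift with classical deflation.
Theorem \ref{theo:lower} covers such windows, but Theorem \ref{theo:main} does not.
Heuristically, $\tau$ shifts near the origin separate the two ends of a window by a
factor of at least $e^{\tau w/2n}$.
We conjecture that $O(n\log(1/\delta)/w)$ shifts suffice when
$\delta \le n^{-C_0}$ and $\log(1/\delta) \ll w \le \sqrt n$.

\begin{thebibliography}{99}

\bibitem{AEK} Alt, J., Erd\H{o}s, L. and Kr\"uger, T.,
Spectral radius of random matrices with independent entries,
Probab. Math. Phys. 2, 221--280, 2021; arXiv:1907.13631.
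\bibitem{AO} Ameur, Y. and Ortega-Cerd\`a, J.,
Beurling--Landau densities of weighted Fekete sets and correlation kernel estimates,
J. Funct. Anal. 263, 1825--1861, 2012.
\bibitem{BD} Bai, Z. and Demmel, J.,
On a block implementation of Hessenberg multishift QR iteration,
Int. J. High Speed Comput. 1, 97--112, 1989.
\bibitem{BGKS1} Banks, J., Garza-Vargas, J., Kulkarni, A. and Srivastava, N.,
Pseudospectral shattering, the sign function, and diagonalization in nearly matrix
multiplication time, Found. Comput. Math. 23, 1959--2047, 2023.
\bibitem{BGKS2} Banks, J., Garza-Vargas, J., Kulkarni, A. and Srivastava, N.,
Overlaps, eigenvalue gaps, and pseudospectrum under real Ginibre and absolutely
continuous perturbations, arXiv:2005.08930.
\bibitem{BGVS} Banks, J., Garza-Vargas, J. and Srivastava, N.,
Global convergence of Hessenberg shifted QR I, II, III,
arXiv:2111.07976, 2205.06810, 2205.06804.
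\bibitem{BYY} Bourgade, P., Yau, H.-T. and Yin, J.,
Local circular law for random matrices,
Probab. Theory Related Fields 159, 545--595, 2014.
\bibitem{BBM1} Braman, K., Byers, R. and Mathias, R.,
The multishift QR algorithm. Part I: Maintaining well-focused shifts and level 3
performance, SIAM J. Matrix Anal. Appl. 23, 929--947, 2002.
\bibitem{BBM2} Braman, K., Byers, R. and Mathias, R.,
The multishift QR algorithm. Part II: Aggressive early deflation,
SIAM J. Matrix Anal. Appl. 23, 948--973, 2002.
\bibitem{CGT} Chen, T., Greenbaum, A. and Trogdon, T.,
GMRES, pseudospectra, and Crouzeix's conjecture for shifted and scaled Ginibre matrices,
arXiv:2303.02042.
\bibitem{Colbrook} Colbrook, M. J.,
Schur decomposition with logarithmic precision in cubic time up to logarithmic factors,
arXiv:2611.29923.
\bibitem{Francis} Francis, J. G. F.,
The QR transformation, Parts 1 and 2, Comput. J. 4, 265--271 and 332--345, 1961--1962.
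\bibitem{GVL} Golub, G. H. and Van Loan, C. F.,
Matrix Computations, 4th edition, Johns Hopkins University Press, 2013.
\bibitem{GKKS} Granat, R., K{\aa}gstr\"om, B., Kressner, D. and Shao, M.,
Algorithm 953: Parallel library software for the multishift QR algorithm with
aggressive early deflation, ACM Trans. Math. Software 41, no. 4, 2015.
\bibitem{Kressner} Kressner, D.,
The effect of aggressive early deflation on the convergence of the QR algorithm,
SIAM J. Matrix Anal. Appl. 30, 805--821, 2008.
\bibitem{KV} Krishnapur, M. and Vir\'ag, B.,
The Ginibre ensemble and Gaussian analytic functions, arXiv:1112.2457.
\bibitem{Kuijlaars} Kuijlaars, A. B. J.,
Which eigenvalues are found by the Lanczos method?,
SIAM J. Matrix Anal. Appl. 22, 306--321, 2000.
\bibitem{LST1} Leite, R. S., Saldanha, N. C. and Tomei, C.,
The asymptotics of Wilkinson's shift: loss of cubic convergence,
Found. Comput. Math. 10, 15--36, 2010; arXiv:0807.0415.
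\bibitem{LST2} Leite, R. S., Saldanha, N. C. and Tomei, C.,
Dynamics of the symmetric eigenvalue problem with shift strategies,
Int. Math. Res. Not., 2013; arXiv:1108.6030.
\bibitem{Renegar} Renegar, J.,
On the worst-case arithmetic complexity of approximating zeros of polynomials,
J. Complexity 3, 90--113, 1987.
\bibitem{Smale} Smale, S.,
Complexity theory and numerical analysis, Acta Numerica 6, 523--551, 1997.
\bibitem{Wilkinson} Wilkinson, J. H.,
Global convergence of tridiagonal QR algorithm with origin shifts,
Linear Algebra Appl. 1, 409--420, 1968.
\bibitem{Yin} Yin, J.,
The local circular law III: general case,
Probab. Theory Related Fields 160, 679--732, 2014.

\end{thebibliography}
\end{document}
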